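\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Quantum supergroups via Hall algebras of flagged complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\DHall}{\mathcal{DH}}
\newcommand{\DHred}{\mathcal{DH}_{\mathrm{red}}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
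\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}
\newcommand{\lra}{\longrightarrow}
\newcommand{\into}{\lhook\joinrel\longrightarrow}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bK}{\mathbf K}

\begin{document}

\begin{abstract}
We realize quantum enveloping algebras of basic Lie superalgebras in Hall algebras of $\Z_2$-graded complexes over a finite field. The odd roots come from Steinberg modules placed at some of the vertices of a quiver.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Ringel \cite{ringel} and Green \cite{green} showed that the positive part of a quantum group can be obtained by counting extensions of quiver representations over a finite field $\F_q$. Bridgeland \cite{bridgeland} obtained the whole quantum group, at $t=\sqrt q$, by counting extensions of $\Z_2$-graded complexes of projectives and inverting the acyclic ones. His method has since been extended to Frobenius categories \cite{gorsky}, to hereditary categories without projectives \cite{lupeng}, and to quantum symmetric pairs \cite{luwang}.

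We consider the corresponding problem for quantum supergroups. There is an immediate obstruction. An isotropic odd simple root gives a relation
\begin{equation}\label{square}
E_i^2=0,
\end{equation}
whereas in a Hall algebra the square of an object $S$ always contains $S\oplus S$. A second difficulty is that the even simple roots of $\fsl(m|n)$ have norms of both signs, so that the parameters $t$ and $t^{-1}$ must arise from a single field.

Several other constructions are known. When there are no isotropic simple roots, the quantum supergroup is related to an ordinary quantum group by a twist \cite{cflw}, and Fan and Li \cite{fanli} gave a geometric model for $\osp(1|2)$. Khovanov and Sussan \cite{ks} categorified the positive part for $\fgl(m|1)$ using dg algebras. Negu\c{t} \cite{negut} constructed surjections from $K$-theoretic Hall algebras of quivers with potential onto halves of orthosymplectic quantum affine and toroidal superalgebras. The work closest to ours is that of Du and Gu \cite{dugu}, who built quantum $\fgl(m|n)$ from $q$-Schur superalgebras. To our knowledge, no construction of Ringel--Hall type has been given in the presence of the relation \eqref{square}, even for the positive part.

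In this paper we give one, for the whole algebra, by introducing coefficients into Bridgeland's construction. Two further ideas are borrowed. The first is that odd directions correspond to the sign representation of the Hecke algebra, as in super Schur--Weyl duality \cite{mitsuhashi,dugu}; over a finite field this becomes the Steinberg module. The second, which we use to compute dimensions, is to lengthen a Dynkin diagram and then apply the standard involution of symmetric functions. This comes from super duality \cite{clw}.

\subsection{Main result}\label{mainsec}
Let $\Gamma$ be a quiver, or more generally a species over $k=\F_q$, with no oriented cycles. Let $\A$ be its category of finite-dimensional representations. Choose a set $\Omega$ of vertices, to be called \emph{marked}. For a projective $P$ and a vertex $a$ with simple module $S_a$, put
\[\tp_aP=\Hom(P,S_a)^\vee,\]
a vector space over the field $k_a=\End(S_a)$.

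A \emph{flagged complex} is a $\Z_2$-graded complex of projectives $M_1\rightleftarrows M_0$, together with complete flags in $\tp_aM_0$ and $\tp_aM_1$ for all $a\in\Omega$. The differential need not preserve the flags. An extension of flagged complexes is again flagged, by concatenation, and so flagged complexes span a Hall algebra. We impose one family of relations: \emph{the sum over all choices of one member of one flag, the remaining data being fixed, is zero.}

We then invert the acyclic complexes and reduce as in \cite{bridgeland}, and finally insert a Koszul sign in the product. The result is a superalgebra $\SH(\A,\Omega)$. When $\Omega$ is empty it is Bridgeland's reduced algebra.

\begin{thm}\label{first}
Let $\g$ be one of the Lie superalgebras
\[\fsl(m|n),\quad \osp(m|2n),\quad F(4),\quad G(3),\quad D(2,1;\alpha),\]
where $m,n\geq 1$ and $\alpha\in\mathbb Q\setminus\{0,-1\}$. For a suitable choice of simple roots and normalization of the invariant form, there is a marked species and an embedding of superalgebras
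\[R\colon \U_t(\g)\into\SH(\A,\Omega),\qquad t=\sqrt q.\]
For $\fsl(m|n)$, and for $\osp(m|2n)$ with $m\geq2$, the species is of Dynkin type and $R$ is an isomorphism.
\end{thm}

This is Kac's list \cite{kac} of the basic classical Lie superalgebras which are not Lie algebras, except that $\fsl(n|n)$ replaces its simple quotient and that $\alpha$ is rational. The restriction on $\alpha$ is what makes the form integral.

The smallest example is a single marked vertex, which gives $\fsl(1|1)$. Here $E$ is the space $k$ placed in degree $0$, and $E^2$ is a multiple of the space $k^2$ with a chosen line. The $q+1$ choices of line are isomorphic and their sum is zero, which is \eqref{square}.

In general a marked top may occur in either degree of a complex, and the two degrees count with opposite signs. This is how norms of both signs appear. Complexes therefore play a role even in the positive part.

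The construction also applies to infinite-dimensional superalgebras.

\begin{thm}\label{second}
An embedding $\U_t(\g)\into\SH(\A,\Omega)$ also exists in the following cases.
\begin{itemize}
\item[(i)] $\g$ is the derived affine superalgebra $\widehat{\fsl}(m|n)$, with $m,n\geq1$ and $m\neq n$, for a suitable choice of simple roots.
\item[(ii)] The Cartan datum of $\g$ is obtained from a symmetrizable Kac--Moody datum by making an arbitrary set of simple roots odd and isotropic, leaving the other inner products unchanged.
\end{itemize}
\end{thm}

\subsection{Assumptions}\label{ass}
A species has a finite extension $k_i$ of $k$ at each vertex $i\in I$, and a finite-dimensional bimodule on each arrow. We write $d_i=[k_i:k]$. An arrow $i\to j$ contributes to $\Ext^1(S_i,S_j)$. We always assume that
\begin{itemize}
\item[(a)] $\Gamma$ is finite and has no oriented cycles,
\item[(b)] $\dim_{k_a}\Ext^1(S_i,S_a)\leq1$ for all $i\in I$ and $a\in\Omega$.
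\end{itemize}
By (a), the category $\A$ is hereditary, of finite length, and has enough projectives. Condition (b) is not needed to define the Hall algebra. It ensures that the minimal resolution of a simple module can be flagged in only one way.

Let $\alpha_i\in K(\A)$ be the class of $S_i$, and let $\eu{-}{-}=\dim_k\Hom-\dim_k\Ext^1$ be the Euler form. Put $n_a(\alpha)=\eu{\alpha}{\alpha_a}/d_a$, so that $n_a(P)=\dim_{k_a}\tp_aP$ for $P$ projective. The marking determines a symmetric form and a parity on $K(\A)$:
\begin{equation}\label{form}
\begin{split}
(\alpha,\beta)&=\eu\alpha\beta+\eu\beta\alpha-2\sum_{a\in\Omega}d_a\,n_a(\alpha)\,n_a(\beta),\\
p(\alpha)&=\sum_{a\in\Omega}n_a(\alpha)\pmod 2 .
\end{split}
\end{equation}
These will be the Cartan data of our superalgebras.

\subsection{Further directions}
We do not treat $\widehat{\fsl}(n|n)$ or the affine orthosymplectic series, and we make no claim of surjectivity for the exceptional algebras or for $\osp(1|2n)$. It would be interesting to know whether reflection functors induce the odd reflections of Lie superalgebras. One can also ask what bases are obtained on replacing functions by perverse sheaves on stacks of flagged complexes.

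\subsection*{Notation}
All algebras are over $\C$, and $t=+\sqrt q$. Inside a bilinear form we do not distinguish an object from its class. We write $V_G$ for coinvariants. The Hilbert series of a $\Z^I$-graded space is $h(V)=\sum_\alpha\dim V_\alpha\, z^\alpha$, and inequalities between such series are meant coefficientwise.

\section{Background}
This section collects what we need about quantum supergroups, Steinberg modules and complexes.

\subsection{Nichols algebras}\label{nichols}
Let $\theta=(\theta_{ij})_{i,j\in I}$ be a matrix of nonzero complex numbers. Let $T$ be the free algebra on symbols $e_i$, graded by $\deg e_i=\alpha_i$. Define operators $\partial_i$ on $T$ by $\partial_i(1)=0$ and
\begin{equation}\label{der}
\partial_i(e_jx)=\delta_{ij}\,x+\theta_{ij}\,e_j\,\partial_i(x).
\end{equation}
Let $\J(\theta)$ be the span of those homogeneous elements, of any length $l>0$, which are killed by all products of $l$ of these operators. The Nichols algebra is $\B(\theta)=T/\J(\theta)$.

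We use two standard facts \cite{as}. First, $T$ is a braided Hopf algebra with primitive generators $e_i$, and $\J(\theta)$ is a Hopf ideal. Second, $h(\B(\theta))$ depends only on the numbers $\theta_{ii}$ and $\theta_{ij}\theta_{ji}$.

\subsection{Quantum enveloping superalgebra}
A Cartan datum consists of a symmetric integral form $(-,-)$ on $\bigoplus_{i\in I}\Z\alpha_i$ and parities $p_i\in\{0,1\}$. Write $\J$ and $\B$ for the ideal and the Nichols algebra attached to
\[\theta_{ij}=(-1)^{p_ip_j}\,t^{(\alpha_i,\alpha_j)}.\]
The superalgebra $\U_t(\g)$ has commuting even generators $K_i^{\pm1}$, and generators $E_i,F_i$ of parity $p_i$. The relations are
\begin{gather}
K_iE_j=t^{(\alpha_i,\alpha_j)}E_jK_i,\qquad K_iF_j=t^{-(\alpha_i,\alpha_j)}F_jK_i,\label{rel1}\\
E_iF_j-(-1)^{p_ip_j}F_jE_i=\delta_{ij}\,\frac{K_i-K_i^{-1}}{t-t^{-1}},\label{rel2}
\end{gather}
together with $x(E)=0=x(F)$ for all $x\in\J$. This is the usual definition by means of the radical of a pairing \cite{yamane,yamane2}. The ideal $\J$ contains \eqref{square}, the quantum Serre relations, and the higher Serre relations peculiar to superalgebras. The next lemma allows us to avoid listing them.

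\begin{lemma}\label{compare}
Let $D$ be a $\Z^I$-graded algebra containing elements $E_i,F_i,K_i^{\pm1}$ of degrees $\alpha_i,-\alpha_i,0$, such that the $K_i$ commute and \eqref{rel1} and \eqref{rel2} hold. Let $C^+$ and $C^-$ be the subalgebras generated by the $E_i$ and by the $F_i$. Suppose that the $K_i$ are algebraically independent and that the multiplication map
\[C^+\otimes\C[K_i^{\pm1}]\otimes C^-\lra D\]
is injective. Then the kernels of the maps $T\to C^\pm$ are contained in $\J$.

If moreover $\dim C^\pm_{\pm\alpha}\leq\dim\B_\alpha$ for all $\alpha$, the given elements define an embedding $\U_t(\g)\into D$.
\end{lemma}

\begin{proof}
Induction on length shows that the supercommutator with $F_i$ has the form
\begin{equation}\label{comm}
[F_i,x(E)]=\lambda_i\big(K_i\cdot(\partial'_ix)(E)-K_i^{-1}\cdot(\partial_ix)(E)\big),
\end{equation}
where $\lambda_i\neq0$, and $\partial_i'$ is defined by \eqref{der} with $\theta_{ij}$ inverted. If $x(E)=0$, the hypothesis gives $(\partial_ix)(E)=0$. So the kernel of $T\to C^+$ is a proper graded ideal stable under all $\partial_i$, and therefore lies in $\J$. The same argument applies to $C^-$, with the roles of $K_i$ and $K_i^{-1}$ exchanged.

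Under the dimension hypothesis both kernels equal $\J$, and we get a homomorphism $\U_t(\g)\to D$. The multiplication map from $\B\otimes\C[K_i^{\pm1}]\otimes\B$ to $\U_t(\g)$ is surjective, and its composite with this homomorphism is injective. Hence the homomorphism is injective.
\end{proof}

\subsection{Dimensions}
For a set $\Delta$ of positive roots put
\[\Pi(\Delta)=\prod_{\beta\in\Delta\text{ even}}\frac1{1-z^\beta}\ \prod_{\beta\in\Delta\text{ odd}}(1+z^\beta).\]

\begin{thm}[Kharchenko, Heckenberger]\label{pbw}
\begin{itemize}
\item[(i)] For a system of simple roots of $\fsl(m|n)$ or $\osp(m|2n)$, with positive roots $\Delta^+$, one has $h(\B)=\Pi(\Delta^+)$.
\item[(ii)] For a system of simple roots of $\widehat{\fsl}(m|n)$ with $m+n\geq3$, let $\Delta^+_{\mathrm{re}}$ be the set of positive roots $\varepsilon_a-\varepsilon_b+l\delta$ with $a\neq b$. Then $h(\B)=\Pi(\Delta^+_{\mathrm{re}})\cdot G$, where $G$ has non-negative coefficients and constant term $1$.
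\end{itemize}
\end{thm}

These are special cases of the PBW theorem for Nichols algebras \cite{kharchenko}, combined with the invariance of their roots under the Weyl groupoid \cite{heckenberger}. Since $t$ is not a root of unity, the reflections of this groupoid are the even and odd reflections of $\g$. For the identification in finite type see also \cite{aay}.

\subsection{Steinberg modules}
Let $V$ be a finite-dimensional space over a field with $Q$ elements. A \emph{panel} is a set of $Q+1$ complete flags which differ only in one fixed position. The Steinberg module $\St(V)$ is the complex vector space with basis the complete flags, modulo the sums over panels. It is one-dimensional if $\dim V\leq1$.

It is classical that $\St(V)$ is an irreducible representation of $\GL(V)$. It can be identified with the space of functions on flags whose sums over panels vanish, and this gives an invariant, positive definite inner product with
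\begin{equation}\label{inner}
(\phi\mid\phi')=(-Q)^{-\ell(\phi,\phi')},
\end{equation}
where $\ell$ is the length of the relative position of the two flags. In particular $(\St(V)\otimes\St(V))_{\GL(V)}$ is one-dimensional, and every pair of flags has nonzero image in it.

Given an exact sequence $0\to V'\to V\to V''\to0$, a flag in $V'$ followed by the preimage of a flag in $V''$ is a flag in $V$. This operation takes panels to panels, and so defines an associative product
\[\St(V')\otimes\St(V'')\lra\St(V),\qquad y\otimes x\mapsto y\cdot x,\]
which we call concatenation.

Now fix a filtration $0=V_0\subset\dots\subset V_s=V$, and let $U$ be the unipotent radical of its stabilizer. A flag $\phi$ induces flags $\gr\phi$ in the quotients $V_c/V_{c-1}$. Each step of $\phi$ contributes to exactly one quotient, so $\phi$ determines a word $c_1c_2\cdots$ in the letters $1,\dots,s$. Let $\ell(\phi)$ be the number of inversions of this word.

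\begin{lemma}\label{stein}
The rule $\phi\mapsto(-Q)^{-\ell(\phi)}\gr\phi$ defines an isomorphism
\[\St(V)_U\cong\bigotimes_c\St(V_c/V_{c-1}),\]
whose inverse is concatenation.
\end{lemma}

\begin{proof}
By the Bruhat decomposition, the $U$-orbit of a flag is determined by its word and its induced flags. Consider the panel through $\phi$ in position $j$. If $c_j>c_{j+1}$, it consists of $Q$ flags in the orbit of $\phi$, and one flag having the same induced flags but with these two letters exchanged. The resulting relations express each $\phi$ as $(-Q)^{-\ell(\phi)}$ times the concatenation of $\gr\phi$. The panels with $c_j=c_{j+1}$ give exactly the panel relations in the quotients.
\end{proof}

\subsection{Complexes}\label{complexes}
A \emph{complex} $M$ will mean a pair of projectives of $\A$ with maps $d_1\colon M_1\to M_0$ and $d_0\colon M_0\to M_1$ whose composites vanish. Its class in $K(\A)$ is $M_0-M_1$. The shift $M^*$ exchanges the two terms and changes the sign of the differential.

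Let $K_P$ be the complex with $M_0=M_1=P$, $d_1=1$ and $d_0=0$. A projective resolution $0\to P\to Q\to A\to0$ is regarded as a complex with $M_1=P$, $M_0=Q$ and $d_0=0$. The minimal resolution is denoted
\[C_A=(P_A\to Q_A),\]
and we abbreviate $C_{S_i}$ to $C_i=(P_i\to Q_i)$. Thus $Q_i$ is the projective cover of $S_i$. The differential of $C_A$ vanishes on tops.

The following facts are proved in \cite[Sections 3 and 4]{bridgeland}.
\begin{itemize}
\item[(C1)] Every complex is isomorphic to $K_P\oplus C_A\oplus C_B^*\oplus K_Q^*$, with $P,A,B,Q$ unique up to isomorphism.
\item[(C2)] $\Ext^1(M,N)$ is the space of homotopy classes of morphisms $M\to N^*$. It vanishes if $M$ or $N$ is acyclic. The connecting map in homology gives $\Ext^1(C_A,C_B^*)\cong\Hom(A,B)$.
\item[(C3)] One has $\Hom(K_P,M)=\Hom(P,M_1)$ and $\Hom(M,K_P)=\Hom(M_0,P)$. A morphism $C_A\to C_B^*$ is zero in degree $0$ and arbitrary in degree $1$.
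\item[(C4)] Let $C=(P\to Q)$ and $C'=(P'\to Q')$ resolve $A$ and $A'$. Then $\Ext^1(C,C')=\Ext^1(A,A')$, and each extension of complexes resolves the corresponding extension of modules. Moreover
\[|\Hom(C,C')|=|\Hom(Q,P')|\cdot|\Hom(A,A')|.\]
\end{itemize}

\section{Hall algebras of flagged complexes}
We now construct $\SH(\A,\Omega)$ for an arbitrary marked species satisfying the conditions of Section \ref{ass}, and establish the relations \eqref{rel1} and \eqref{rel2}.

\subsection{Hall algebra}
For a complex $M$ put
\[\St(M)=\bigotimes_{a\in\Omega}\St(\tp_aM_0)\otimes\St(\tp_aM_1),\]
each Steinberg module being formed over the field $k_a$. Define
\[\HH=\bigoplus_M\St(M)_{\Aut(M)},\]
where $M$ runs over isomorphism classes. This is the space described in Section \ref{mainsec}. We write $[M,x]$ for the class of $x\in\St(M)$.

An exact sequence of complexes $0\to N\to L_\xi\to M\to0$ splits in each degree, so it induces exact sequences of tops. We can therefore set
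\begin{equation}\label{prod}
[M,x]*[N,y]=\frac{t^{\eu{M_0}{N_0}+\eu{M_1}{N_1}}}{|\Hom(M,N)|}\sum_{\xi\in\Ext^1(M,N)}[L_\xi,\,y\cdot x].
\end{equation}
This descends to coinvariants, since automorphisms of $M$ and $N$ permute the classes $\xi$.

\begin{lemma}
The product \eqref{prod} is associative, and the shift defines an algebra involution of $\HH$.
\end{lemma}

\begin{proof}
Consider the block triangular differentials on $N\oplus M$ whose diagonal blocks are the given ones. Each class $\xi$ is represented by
\[q^{\eu{M_0}{N_0}+\eu{M_1}{N_1}}/|\Hom(M,N)|\]
of them. So \eqref{prod} is $t^{-\eu{M_0}{N_0}-\eu{M_1}{N_1}}$ times the sum over all such differentials. Either bracketing of a triple product is then the same power of $t$ times the sum over all triangular differentials with three given diagonal blocks. The flags agree because concatenation is associative. The last statement holds because the definition is symmetric in the two degrees.
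\end{proof}

\subsection{Normal forms}
Introduce symmetric bicharacters of $K(\A)$ by
\begin{gather*}
u(\alpha,\beta)=\prod_{a\in\Omega}(-q^{d_a})^{-n_a(\alpha)n_a(\beta)},\\
\chi(\alpha,\beta)=t^{\eu\alpha\beta+\eu\beta\alpha}\,u(\alpha,\beta)=(-1)^{\sum_{a\in\Omega} n_a(\alpha)n_a(\beta)}\,t^{(\alpha,\beta)}.
\end{gather*}
For $A\in\A$ put
\[W(A)=\St(C_A)_{\Aut(C_A)}.\]

Let $M=K_P\oplus C_A\oplus C_B^*\oplus K_Q^*$. The \emph{normal order} of the four summands is the order written in degree $0$, and the opposite order in degree $1$. Choose flags in the marked tops of $P$ and of $Q$, and use the same flags in both degrees. For $x\in\St(C_A)$ and $y\in\St(C_B)$, let
\[\{P,x,y,Q\}\in\St(M)_{\Aut(M)}\]
be obtained by concatenating these flags with $x$ and the shift of $y$, in normal order. We abbreviate $\{0,x,y,0\}$ to $\{x,y\}$. Note that $\{x,y\}^*=\{y,x\}$.

\begin{lemma}\label{normal}
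The element $\{P,x,y,Q\}$ does not depend on the chosen flags, and defines an isomorphism
\[W(A)\otimes W(B)\cong\St(M)_{\Aut(M)}.\]
Concatenating in another order multiplies it by $u(X,Y)$ for each pair of terms $X,Y$ of the same degree which are out of order. If $M$ is acyclic, every choice of flags gives a nonzero element of $\St(M)_{\Aut(M)}$.
\end{lemma}

\begin{proof}
The normal order filters each marked top of $M$. We claim that $\Aut(M)$ preserves these filtrations. In degree $0$, the first step is the image of the differential on tops and the third step is its kernel. The second step is then preserved because morphisms $C_A\to C_B^*$ vanish in degree $0$. Degree $1$ follows by shifting.

Next, the image of $\Aut(M)$ contains the product of the corresponding unipotent radicals. By (C3), any map in degree $0$ from a later summand to an earlier one extends to a morphism of complexes $s$. Its component in degree $1$ is either zero or factors through the differential of a minimal resolution, and so vanishes on tops. Also, any family of linear maps between the tops of two projectives lifts to a map of projectives. The automorphisms $1+s$ therefore generate the unipotent radicals in degree $0$, independently at each vertex, and act trivially on the tops in degree $1$. Again degree $1$ follows by shifting.

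The four summands have no indecomposable summand in common, so the diagonal blocks of an automorphism of $M$ are automorphisms. Lemma \ref{stein} now identifies $\St(M)_{\Aut(M)}$ with
\[\St(K_P)_{\Aut(P)}\otimes W(A)\otimes W(B)\otimes\St(K_Q)_{\Aut(Q)},\]
and gives the rule for reordering. Since $\Aut(P)$ maps onto $\prod_a\GL(\tp_aP)$, the remaining statements follow from the remark after \eqref{inner}.
\end{proof}

\subsection{Localization and reduction}
From now on $K_P$ also denotes the element $\{P,1,1,0\}$ of $\HH$, and $K_P^*$ its shift.

\begin{lemma}\label{acyclic}
Left multiplication by $K_P$ takes $\{P',x,y,Q\}$ to a nonzero multiple of $\{P\oplus P',x,y,Q\}$, and $K_P*K_{P'}=K_{P\oplus P'}$. For any $m=[M,w]$,
\[K_P*m=\chi(P,M)\,m*K_P,\qquad K_P^**m=\chi(P,M)^{-1}\,m*K_P^*.\]
\end{lemma}

\begin{proof}
We may take $m=\{P',x,y,Q\}$. By (C2) only the split extension occurs in either product. By (C3) the scalar in \eqref{prod} is $t^{\eu PM}$ for $K_P*m$, and $t^{-\eu MP}$ for $m*K_P$.

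In $K_P*m$ the flags of $P$ come last. This is normal in degree $1$, while in degree $0$ they have to be moved past everything except $P'$. In $m*K_P$ they come first, and the same move is needed in degree $1$. In each case the resulting flags on the tops of $P\oplus P'$ agree in the two degrees. So Lemma \ref{stein} gives
\begin{align*}
K_P*m&=t^{\eu PM}\,u(P,M_0-P')\,\{P\oplus P',x,y,Q\},\\
m*K_P&=t^{-\eu MP}\,u(P,M_1-P')\,\{P\oplus P',x,y,Q\}.
\end{align*}
The statements about $K_P$ follow, and the one about $K_P^*$ is obtained by shifting.
\end{proof}

We can thus invert all $K_P$ and $K_P^*$. Call the resulting algebra $\DHall$. It contains elements $K_\alpha,K_\alpha^*$ depending multiplicatively on $\alpha\in K(\A)$, and by Lemmas \ref{normal} and \ref{acyclic},
\begin{equation}\label{basis}
\DHall=\bigoplus_{\alpha,\beta,A,B}K_\alpha*K_\beta^**\{W(A),W(B)\}.
\end{equation}
It is bigraded by the classes of the terms $(M_0,M_1)$. The elements $K_\alpha*K_\alpha^*$ are central, and we define $\DHred$ by setting them equal to $1$. This algebra is still graded by the class $M_0-M_1$.

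\subsection{Triangular decomposition}
For $x\in W(A)$ put
\[E_x=K_{P_A}^{-1}*[C_A,x],\qquad F_x=E_x^*.\]
Let $\DHall^+\cong\bigoplus_AW(A)$ be the span of the $E_x$, and let $\DHall^-$ be its shift. By Lemma \ref{acyclic}, replacing $C_A$ by any other resolution of $A$ gives the same subspace. It follows from (C4) that $\DHall^\pm$ are subalgebras.

\begin{lemma}\label{split}
For $x\in W(A)$ and $y\in W(B)$, the split extension contributes the same term
\[t^{-\eu{P_A}{B}-\eu{P_B}{A}}\,u(P_A,P_B)\;K_{P_A}^{-1}*(K_{P_B}^*)^{-1}*\{x,y\}\]
to $E_x*F_y$ and to $F_y*E_x$.
\end{lemma}

\begin{proof}
In $E_x*F_y$, moving $(K_{P_B}^*)^{-1}$ to the left gives a factor $\chi(P_B,A)^{-1}$. By (C3), the scalar in \eqref{prod} is $t^{\eu{Q_A}{P_B}-\eu{P_A}{Q_B}}$. The flags of $C_B^*$ come first, which is out of order in degree $0$ only, and this gives a factor $u(Q_A,P_B)$. Substituting $Q_A=P_A+A$ and $Q_B=P_B+B$ yields the stated scalar. It is symmetric in $A$ and $B$, and $F_y*E_x=(E_y*F_x)^*$.
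\end{proof}

\begin{lemma}\label{tri}
Multiplication defines a linear isomorphism
\[\DHall^+\otimes\C[K(\A)]\otimes\DHall^-\lra\DHred.\]
\end{lemma}

\begin{proof}
Filter $\DHred$ by the total length of the homology. A non-split extension of $C_A$ by $C_B^*$ has nonzero connecting map, by (C2), and hence smaller homology than the split one. By Lemma \ref{split}, the leading term of $E_x*K_\alpha*F_y$ is therefore $K_{\alpha-P_A+P_B}*\{x,y\}$, times a nonzero scalar depending only on $A$, $B$ and $\alpha$. Now use Lemma \ref{normal} and \eqref{basis}.
\end{proof}

\subsection{Commutation relations}
By assumption (b), the complex $C_i$ can be flagged in exactly one way. Let $E_i$ and $F_i$ be the corresponding elements, and put $K_i=K_{\alpha_i}$.

\begin{lemma}\label{relations}
For all $f\in\DHall^+$ one has
\[f*F_i-F_i*f\in K_i^**\DHall^++K_i*\DHall^+.\]
Moreover there are nonzero constants $c_i$ such that
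\[E_j*F_i-F_i*E_j=\delta_{ij}\,c_i\,(K_i^*-K_i).\]
\end{lemma}

\begin{proof}
Take $f=E_x$ with $x\in W(A)$. The split terms cancel by Lemma \ref{split}. Note that if $L$ is a complex with $H_1(L)=0$, then in (C1) one has $B=0$ and $Q\cong\ker d_1$.

A non-split extension $L$ of $C_A$ by $C_i^*$ corresponds to a surjection $A\to S_i$. It has $H_1(L)=0$ and $\ker d_1=Q_i$. Its contribution to $f*F_i$ therefore lies in $K_i^**K_\gamma*\DHall^+$ for some $\gamma$, and comparing bidegrees shows that $\gamma=0$.

A non-split extension $L$ of $C_i^*$ by $C_A$ corresponds to an injection $S_i\to A$. It has $H_1(L)=0$, and $\ker d_1$ is isomorphic to the kernel $P_i$ of $Q_i\to A$. Its contribution to $F_i*f$ lies in $K_\gamma*\DHall^+$, and this time the bidegree gives $\gamma=\alpha_i$. This proves the first claim.

Now let $A=S_j$. If $j\neq i$ there are no non-split extensions. If $j=i$, the non-split extensions of $C_i$ by $C_i^*$ are acyclic. They form a single orbit of $\Aut(C_i)$, which acts trivially on $\St(C_i)$. So they all make the same contribution, and this is nonzero by the last statement of Lemma \ref{normal}. Their total is thus $c_iK_i^*$ with $c_i\neq0$. Shifting shows that the corresponding part of $F_i*E_i$ is $c_iK_i$.
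\end{proof}

\subsection{Signs}
Order the set $\Omega$. For a complex $M$, let $v(M)$ be the list of the numbers $n_a(M_0)$, followed by the list of the numbers $n_a(M_1)$, all taken modulo $2$. This defines a grading of $\DHred$. Write $|v|$ for the sum of the entries of $v$. Then $|v(M)|=p(M)$, and we take this as the parity.

Define $\SH(\A,\Omega)$ to be the space $\DHred$ with the new product
\[fg=\epsilon(v,w)\,f*g,\qquad \epsilon(v,w)=(-1)^{\sum_{r>s}v_rw_s},\]
for $f$ and $g$ of degrees $v$ and $w$. This is the Koszul sign which arises if $\St(V)$ is given the parity of $\dim V$. Since $\epsilon$ is a bicharacter, the product is associative. Products of homogeneous elements are only rescaled, so $\DHall^\pm$ remain subalgebras and Lemma \ref{tri} still holds.

\begin{lemma}\label{signs}
Put $\bE_i=E_i$ and $\bK_i=(\sqrt{-1})^{p_i}K_i$. There are nonzero multiples $\bF_i$ of $F_i$ such that these elements of $\SH(\A,\Omega)$ satisfy the relations \eqref{rel1} and \eqref{rel2} for the datum \eqref{form}.
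\end{lemma}

\begin{proof}
We have $\epsilon(v,w)\epsilon(w,v)=(-1)^{|v||w|+v\cdot w}$. Let $n$ be the list of the $n_a(\alpha_i)$. The degrees of $E_i$, $F_i$ and $K_i$ are $(n,0)$, $(0,n)$ and $(n,n)$.

The twist therefore cancels the sign in $\chi$ in Lemma \ref{acyclic}. This gives \eqref{rel1}, and shows that the $\bK_i$ commute. Also $E_iF_j=E_i*F_j$ and $F_jE_i=(-1)^{p_ip_j}F_j*E_i$, so the commutator of Lemma \ref{relations} becomes a supercommutator. Finally $K_iK_i^*=(-1)^{p_i}$, so that $\bK_i^{-1}=(\sqrt{-1})^{p_i}K_i^*$. Hence $K_i^*-K_i$ is a nonzero multiple of $\bK_i-\bK_i^{-1}$.
\end{proof}

For a subset $J\subset I$, let $C_J^+\subset\DHall^+$ be the subalgebra generated by the $\bE_j$ with $j\in J$. Let $\B_J$ and $\U_t(\g_J)$ be the algebras attached to the restriction of \eqref{form} to $J$.

\begin{cor}\label{criterion}
One has $h(C_J^+)\geq h(\B_J)$. If equality holds, the elements of Lemma \ref{signs} indexed by $J$ define an embedding $\U_t(\g_J)\into\SH(\A,\Omega)$.
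\end{cor}

\begin{proof}
The shift shows that the subalgebras generated by the $\bE_j$ and by the $\bF_j$ have the same dimensions. Apply Lemma \ref{compare}, using Lemmas \ref{tri} and \ref{signs}.
\end{proof}

\section{Dynkin case}
In this section we compute the dimensions of the spaces $W(A)$, and deduce Theorem \ref{first} for the special linear and orthosymplectic series.

\subsection{Lengthening the quiver}
Fix $r\geq1$. An \emph{$r$-flag} in $V$ is a chain $0=V^0\subset\dots\subset V^r=V$, with repetitions allowed. Let $\Gamma^{(r)}$ be obtained from $\Gamma$ by replacing each marked vertex $a$ with a chain
\[(a,1)\to(a,2)\to\dots\to(a,r),\]
with $k_a$ at each vertex and on each arrow. Arrows into $a$ now end at $(a,1)$, and arrows out of $a$ start at $(a,r)$.

\begin{lemma}\label{lengthen}
The category of projective representations of $\Gamma^{(r)}$ is equivalent to the category of projective representations of $\Gamma$ equipped with $r$-flags in their marked tops, the morphisms being those which preserve the flags. A morphism is injective on one side precisely if it is injective on the other.
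\end{lemma}

\begin{proof}
A projective with $r$-flags is a direct sum of objects $Q_b$ with $b\notin\Omega$, and of objects $Q_{a,j}$ consisting of $Q_a$ with the flag that jumps at $j$. The space $\Hom(Q_{a,j},Q_{a,j'})$ is $k_a$ if $j\geq j'$ and is zero otherwise. Maps between projectives attached to different vertices of $\Gamma$ vanish on tops, so they all preserve the flags. This is exactly the category of indecomposable projectives of $\Gamma^{(r)}$.

Forgetting the flags corresponds to restricting to the unmarked vertices and the vertices $(a,r)$. The maps along each chain are injective in a projective representation, so this restriction detects injectivity.
\end{proof}

Call an indecomposable representation $X$ of $\Gamma^{(r)}$ \emph{good} if its minimal resolution stays minimal when the flags are forgotten. It then resolves an object $\bar X\in\A$. Let $\mu(X)$ be the monomial in variables $x_{a,j}$ and $y_{a,j}$ whose exponents are the multiplicities of $Q_{a,j}$ in degrees $0$ and $1$ of this resolution.

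Let $\eta$ be the ring homomorphism from symmetric functions to $\Z$ given on power sums by $\eta(\mathsf p_l)=(-1)^{l-1}$. It is the standard involution followed by evaluation at $(1,0,0,\dots)$. So it sends a Schur function $s_\lambda$ to $1$ if $\lambda$ has at most one column, and to $0$ otherwise. We apply $\eta$ separately in each of the alphabets $(x_{a,j})_j$ and $(y_{a,j})_j$.

\begin{lemma}\label{count}
Introduce symbols $z^A$ with $z^{A\oplus B}=z^Az^B$. In the limit of large $r$,
\[\sum_A\dim W(A)\,z^A=\eta\Big(\prod_{X\text{ good}}\frac1{1-\mu(X)\,z^{\bar X}}\Big).\]
\end{lemma}

\begin{proof}
The permutation representation of $\GL(V)$ on flags of type $\nu$ is $\bigoplus_\lambda K_{\lambda\nu}\,\pi_\lambda$. Here the $K_{\lambda\nu}$ are Kostka numbers, and the $\pi_\lambda$ are irreducible, with $\pi_{(1,\dots,1)}=\St(V)$ \cite{steinberg}. For a subgroup $G\subset\GL(V)$, the generating function of $G$-orbits on $r$-flags is therefore $\sum_\lambda\dim(\pi_\lambda)_G\,s_\lambda$. Once $r\geq\dim V$ this determines a symmetric function, whose image under $\eta$ is $\dim\St(V)_G$. The same holds for a subgroup of a product of general linear groups, with one alphabet for each factor.

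Apply this to $\Aut(C_A)$ acting on the marked tops. The left side of the lemma becomes $\eta$ of the generating function of isomorphism classes of minimal resolutions equipped with $r$-flags. The differential of such a resolution vanishes on tops, so it preserves the flags. By Lemma \ref{lengthen}, these objects are exactly the minimal resolutions of direct sums of good representations of $\Gamma^{(r)}$. The Krull--Schmidt theorem gives the product.
\end{proof}

We shall use the following values of $\eta$, all of which are checked by taking logarithms. Here $x$ and $y$ are distinct alphabets.
\begin{equation}\label{values}
\begin{aligned}
\prod_j\frac1{1-x_jz}&\mapsto1+z,&\qquad \prod_{j,j'}\frac1{1-x_jy_{j'}z}&\mapsto\frac1{1-z},\\
\prod_{j<j'}\frac1{1-x_jx_{j'}z}&\mapsto\frac1{1-z},& \prod_{j\leq j'}\frac1{1-x_jx_{j'}z}&\mapsto1 .
\end{aligned}
\end{equation}

\subsection{The classical series}\label{classical}
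Let $\Gamma$ be of type $A_{N-1}$, $B_N$, $C_N$ or $D_N$, with the usual numbering of the vertices, and with every arrow pointing to the larger number. In types $A$ and $D$ all the fields are $k$. In type $B$ take $k_a=\F_{q^2}$ for $a<N$ and $k_N=k$, and in type $C$ do the reverse. Each arrow carries the larger of the fields at its ends.

In the usual coordinates $\alpha_a=\varepsilon_a-\varepsilon_{a+1}$ for $a<N$. The $\varepsilon_a$ are orthogonal for the symmetrized Euler form, with norm $2$ in type $B$ and norm $1$ otherwise.

Choose any $\Omega\subset\{1,\dots,N-1\}$, with $N-1\notin\Omega$ in type $D$. Condition (b) holds, and for $a\in\Omega$ the number $n_a(\beta)$ is the coefficient of $\varepsilon_a$ in $\beta$. So the effect of \eqref{form} is to change the sign of the norm of each marked $\varepsilon_a$ and to make it odd. Writing $s=|\Omega|$ and $m=N-s$, we obtain a system of simple roots for the following superalgebra.
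\[
\begin{array}{c|cccc}
\Gamma&A_{N-1}&B_N&C_N&D_N\\ \hline
\alpha_N&\text{none}&\varepsilon_N&2\varepsilon_N&\varepsilon_{N-1}+\varepsilon_N\\
\g&\fsl(m|s)&\osp(2m+1|2s)&\osp(2s|2m)&\osp(2m|2s)
\end{array}
\]
The roots of $\g$ are those of $\Gamma$, except that for $a\in\Omega$ the vectors $\pm2\varepsilon_a$ are added in types $B$ and $D$ and removed in type $C$.

\begin{thm}\label{dynkin}
In each of these cases the elements of Lemma \ref{signs} define an isomorphism
\[R\colon\U_t(\g)\lra\SH(\A,\Omega).\]
\end{thm}

\begin{proof}
The species $\Gamma^{(r)}$ belongs to the same series as $\Gamma$. Its coordinates are obtained by replacing each marked $\varepsilon_a$ with $\varepsilon_{a,1},\dots,\varepsilon_{a,r}$, and forgetting flags sends each $\varepsilon_{a,j}$ to $\varepsilon_a$. The indecomposables $X$ correspond to the positive roots \cite{dlabringel}.

In Dynkin type the spaces $\Hom$ and $\Ext^1$ from one indecomposable to another are never both nonzero. So no projective occurs in both terms of the minimal resolution of $X$. The exponents of $x_{a,j}$ and $y_{a,j}$ in $\mu(X)$ are therefore the positive and negative parts of the coefficient of $\varepsilon_{a,j}$ in the root of $X$.

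The roots $\varepsilon_{a,j}-\varepsilon_{a,j'}$ are not good, since their resolutions become acyclic. For any other root, each marked top vanishes in at least one of the two degrees, and so the root is good.

We now evaluate the product in Lemma \ref{count} using \eqref{values}, recording only the class of $\bar X$. The roots lying over $\beta=\varepsilon_a\pm\varepsilon_b$, with $a<b$, contribute $1+z^\beta$ if exactly one of $a,b$ is marked, and $(1-z^\beta)^{-1}$ otherwise. A root $\beta=\varepsilon_a$ or $2\varepsilon_a$ with $a$ unmarked contributes $(1-z^\beta)^{-1}$.

It remains to consider the roots lying over a multiple of a marked $\varepsilon_a$. There are none in type $A$. In the other types they are as follows.
\[
\begin{array}{c|c|c}
&\text{roots}&\text{contribution}\\ \hline
B&\varepsilon_{a,j},\quad\varepsilon_{a,j}+\varepsilon_{a,j'}\ (j<j')&(1+z^{\varepsilon_a})(1-z^{2\varepsilon_a})^{-1}\\
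C&\varepsilon_{a,j}+\varepsilon_{a,j'}\ (j\leq j')&1\\
D&\varepsilon_{a,j}+\varepsilon_{a,j'}\ (j<j')&(1-z^{2\varepsilon_a})^{-1}
\end{array}
\]
Thus $h(\DHall^+)=\Pi(\Delta^+)$, where $\Delta^+$ is the set of positive roots of $\g$. By Corollary \ref{criterion} and Theorem \ref{pbw},
\[\Pi(\Delta^+)=h(\DHall^+)\geq h(C_I^+)\geq h(\B)=\Pi(\Delta^+).\]
So equality holds throughout. Corollary \ref{criterion} gives the embedding $R$. Its image contains $\DHall^+$, $\DHall^-$ and all $K_\alpha$, so it is surjective by Lemma \ref{tri}.
\end{proof}

The table contains every $\fsl(m|n)$, and every $\osp(m|2n)$ with $m\geq2$.

To obtain $\osp(1|2n)$, take the species $B_{n+1}$ with all arrows reversed, and $\Omega=\{1,\dots,n\}$. Condition (b) still holds, and $n_a$ is now minus the coefficient of $\varepsilon_{a+1}$. Lengthening at $a$ splits the coordinate $\varepsilon_{a+1}$, and the proof above applies with the letters $x$ and $y$ exchanged. It gives an isomorphism for $\osp(3|2n)$, with odd coordinates $\varepsilon_2,\dots,\varepsilon_{n+1}$. The subset $J=\{2,\dots,n+1\}$ carries the datum of $\osp(1|2n)$. The equality $h(C_I^+)=h(\B)$ restricts to degrees supported on $J$, so Corollary \ref{criterion} gives the required embedding.

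\subsection{Exclusion principle}
The same count shows which objects survive in the Hall algebra.

\begin{cor}
Let $\Gamma$ be of type $A$, $B$ or $C$, as in Theorem \ref{dynkin}. Then $W(A)=0$ if some indecomposable of isotropic class occurs twice as a summand of $A$. The same holds in type $C$ if $A$ has an indecomposable summand of class $2\varepsilon_a$ with $a\in\Omega$. In all other cases $W(A)$ is one-dimensional.
\end{cor}

\begin{proof}
Let $X$ be good, with minimal resolution $P\to Q$. Since $X$ is rigid, the map $\End(P)\oplus\End(Q)\to\Hom(P,Q)$ induced by the differential is onto. Forgetting flags can only enlarge its source. The target is unchanged, because no marked top occurs in both $P$ and $Q$. So $\bar X$ is the unique rigid module in its class.

Hence $\bar X$ is indecomposable, except in type $B$ when its class is $2\varepsilon_a$. In that case it is the sum of two copies of the indecomposable of class $\varepsilon_a$. The result now follows from the computation in the proof of Theorem \ref{dynkin}, keeping the symbols $z^{\bar X}$.
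\end{proof}

Together with \eqref{basis}, this gives a basis of $\U_t(\g)$, canonical up to scalars. It is indexed by $K(\A)$ and by those homotopy classes of complexes whose homology obeys the exclusion rules.

\section{Exceptional and infinite types}
Outside the classical series the generators $\bE_i$ need not generate $\DHall^+$. In this section we verify the criterion of Corollary \ref{criterion} by two other methods.

\subsection{Unmarked vertices}
The first method adapts the positivity argument of Green \cite{green} and of Sevenhant and Van den Bergh \cite{svdb}.

\begin{thm}\label{unmarked}
For any marked species, and $J=I\setminus\Omega$, there is an embedding
\[\U_t(\g_J)\into\SH(\A,\Omega).\]
\end{thm}

\begin{proof}
Let $\A_J\subset\A$ consist of the representations supported on $J$. For $a\in\Omega$, the functor $\Psi_a=\Ext^1(-,S_a)^\vee$ is exact on $\A_J$. Put $\Sigma(A)=\bigotimes_{a\in\Omega}\St(\Psi_aA)$.

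Let $\mathcal F$ be the space of functions $A\mapsto f(A)\in\Sigma(A)$ on $\A_J$ which are equivariant under isomorphisms and supported on finitely many isomorphism classes. If $B\subset L$ has simple quotient, then by assumption (b) concatenation gives a map $\iota_{B,L}\colon\Sigma(B)\to\Sigma(L)$. It is isometric by \eqref{inner}. For $i\in J$ define operators on $\mathcal F$ by
\begin{align*}
(e_if)(L)&=\sum_{B\subset L,\ L/B\cong S_i}\iota_{B,L}\,f(B),\\
(r_if)(B)&=\frac1{|\Ext^1(S_i,B)|}\sum_{\xi\in\Ext^1(S_i,B)}\iota_{B,L_\xi}^\dagger\,f(L_\xi),
\end{align*}
where $\dagger$ denotes the adjoint. Let $1\in\mathcal F$ be the characteristic function of the zero module.

\smallskip
\emph{Step 1: $h(C_J^+)=h(T\cdot1)$.} A module $A\in\A_J$ of class $\sum m_j\alpha_j$ has a resolution
\[\bigoplus_jP_j^{m_j}\lra\bigoplus_jQ_j^{m_j},\]
unique up to isomorphism, and every automorphism of $A$ lifts to it. Its marked tops are zero in degree $0$ and are the spaces $\Psi_aA$ in degree $1$. Resolutions of this form are closed under extensions. By (C4), their product is
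\[[A,x]*[B,y]=\frac{c}{|\Hom(A,B)|}\sum_{\xi\in\Ext^1(A,B)}[L_\xi,y\cdot x],\]
where $c\neq0$ depends only on the classes of $A$ and $B$.

Identify $[A,x]$ with the function $A'\mapsto\sum_gg(x)$, summed over the isomorphisms $g\colon A\to A'$. The group $\Aut(L)$ acts on the exact sequences $0\to B\to L\to A\to0$ with stabilizers $\Hom(A,B)$, and its orbits are the extension classes with middle term $L$. So in each degree, left multiplication by $S_i$ becomes a nonzero multiple of $e_i$. The factors $K_{P_j}^{-1}$ in the $E_j$ do not affect dimensions, by Lemma \ref{acyclic}.

\smallskip
\emph{Step 2: a commutation relation.} We claim that
\begin{equation}\label{boson}
r_ie_j=\delta_{ij}+\theta'_{ij}\,e_jr_i,\qquad\theta'_{ij}=q^{\eu{\alpha_i}{\alpha_j}}\,u(\alpha_i,\alpha_j).
\end{equation}
The value $(r_ie_jf)(B)$ is an average over $\xi$ of a sum over submodules $B'\subset L=L_\xi$ with quotient $S_j$. The terms with $B'=B$ give $\delta_{ij}f(B)$.

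For any other term put $D=B\cap B'$, so that $B/D\cong S_j$ and $B'/D\cong S_i$. Then
\begin{equation}\label{swap}
\iota_{B,L}^\dagger\,\iota_{B',L}=u(\alpha_i,\alpha_j)\;\iota_{D,B}\,\iota_{D,B'}^\dagger .
\end{equation}
This can be checked at each marked vertex $a$ separately. It is trivial if $\Psi_aS_i$ or $\Psi_aS_j$ is zero. Otherwise $H=\Psi_aB$ and $H'=\Psi_aB'$ are distinct hyperplanes in $\Psi_aL$, meeting in $\Psi_aD$.

The image of $\iota_{B,L}$ is the space of invariants of the unipotent radical attached to $H$. So Lemma \ref{stein} gives
\[\iota_{B,L}^\dagger(\phi)=(-q^{d_a})^{-\ell}\,(\phi\cap H),\]
where $\ell$ counts the steps of $\phi$ after the one which leaves $H$. If $\phi$ passes through $H'$, this number exceeds by one the corresponding number for $H\cap H'\subset H'$, and $\phi\cap H$ passes through $H\cap H'$. This proves \eqref{swap}.

Now fix $D\subset B$. The possible $B'$ correspond to the splittings of $L/D$, viewed as an extension of $S_i$ by $S_j$. Consider the exact sequence
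\[\Hom(S_i,S_j)\to\Ext^1(S_i,D)\to\Ext^1(S_i,B)\to\Ext^1(S_i,S_j)\to0.\]
It shows that as $(\xi,B')$ varies, the class of $B'$ is equidistributed in $\Ext^1(S_i,D)$. It also shows that the number of such pairs, divided by $|\Ext^1(S_i,B)|$, is $q^{\eu{\alpha_i}{\alpha_j}}$. Summing over $D$ gives \eqref{boson}.

\smallskip
\emph{Step 3: positivity.} The space $\mathcal F$ has the positive definite inner product
\[(f\mid g)=\sum_L\frac{(f(L)\mid g(L))}{|\Aut(L)|}.\]
Counting exact sequences as in Step 1, we find for $f$ of degree $\beta$ that
\[(e_if\mid g)=\frac{q^{-\eu{\alpha_i}\beta}}{q^{d_i}-1}\,(f\mid r_ig).\]
Let $x\in T$ be homogeneous of length $l>0$. By positivity, $x\cdot1$ vanishes if and only if it is orthogonal to $y\cdot1$ for every monomial $y$ of the same degree. This means that it is killed by all products of $l$ of the operators $r_i$. By \eqref{boson}, this says exactly that $x\in\J(\theta')$.

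Thus $h(C_J^+)=h(\B(\theta'))$. Since $\theta'_{ii}=\theta_{ii}$ and $\theta'_{ij}\theta'_{ji}=\theta_{ij}\theta_{ji}$, this equals $h(\B_J)$, and Corollary \ref{criterion} applies.
\end{proof}

Consider now a datum as in Theorem \ref{second}(ii), with index set $J$. Thus $(\alpha_i,\alpha_j)\leq0$ for $i\neq j$, each odd $\alpha_i$ is isotropic, and for even $i$ one has $(\alpha_i,\alpha_i)=2d_i>0$ with $d_i$ dividing every $(\alpha_i,\alpha_j)$. Put $d_i=1$ for odd $i$.

Choose a species on $J$ without oriented cycles, with fields of degrees $d_i$, and with a bimodule of $k$-dimension $-(\alpha_i,\alpha_j)$ between $i$ and $j$. For each odd $i$, add a marked vertex $i'$ with field $k$ and a single arrow $i\to i'$. Then $n_{i'}(\alpha_j)=-\delta_{ij}$ for $j\in J$, so \eqref{form} restricts to the given datum. The embedding of Theorem \ref{second}(ii) now follows from Theorem \ref{unmarked}.

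\subsection{The exceptional superalgebras}
For the distinguished simple roots \cite{kac}, with the unique odd root listed first, the forms of $F(4)$, $G(3)$ and $D(2,1;c/b)$ can be normalized as
\[
\begin{pmatrix}0&-1&0&0\\-1&2&-2&0\\0&-2&4&-2\\0&0&-2&4\end{pmatrix},\qquad
\begin{pmatrix}0&-1&0\\-1&2&-3\\0&-3&6\end{pmatrix},\qquad
\begin{pmatrix}0&-b&-c\\-b&2b&0\\-c&0&2c\end{pmatrix}.
\]
If $b$ and $c$ are positive integers, all three are of the kind just treated. The isomorphism class of $D(2,1;\alpha)$ is unchanged by $\alpha\mapsto\alpha^{-1}$ and by $\alpha\mapsto-1-\alpha$, so every rational $\alpha\neq0,-1$ can be made positive. Together with Section \ref{classical}, this completes the proof of Theorem \ref{first}.

\subsection{Affine superalgebras}
Let $N\geq3$, and let $\Gamma$ be the quiver with arrows $1\to2\to\dots\to N$ and $1\to N$. Its simple roots are $\alpha_a=\varepsilon_a-\varepsilon_{a+1}$ for $a<N$, and $\alpha_N=\varepsilon_N-\varepsilon_1+\delta$.

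Choose $\Omega\subset\{2,\dots,N-1\}$, and put $n=|\Omega|$ and $m=N-n$. As before, $n_a$ is the coefficient of $\varepsilon_a$, and \eqref{form} is a Cartan datum of $\widehat{\fsl}(m|n)$. Every pair $m>n\geq1$ arises in this way. So Theorem \ref{second}(i) is a consequence of the following result.

\begin{thm}
If $m\neq n$, the elements of Lemma \ref{signs} define an embedding
\[R\colon\U_t(\widehat{\fsl}(m|n))\into\SH(\A,\Omega).\]
\end{thm}

\begin{proof}
Write $H=\DHall^+$ and $C=C_I^+$, with the product of $\SH(\A,\Omega)$.

\smallskip
\emph{Step 1: the Hilbert series of $H$.} The quiver $\Gamma^{(r)}$ has the same shape as $\Gamma$. It has one indecomposable for each positive real root, which is a string module, and its other indecomposables have class in $\Z\delta$ \cite{dlabringel}.

Let $v$ be a vertex in one of the chains. The multiplicities of $Q_v$ in the minimal resolution of $X$ are the dimensions of the cokernel and of the kernel of the arrow into $v$. For a string module these are both nonzero only when the string starts at $v$ and ends just before $v$, and then its class lies in $\Z\delta$.

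Consequently the real roots lying over $\varepsilon_a-\varepsilon_b+l\delta$, with $a\neq b$, are good, and they contribute to Lemma \ref{count} just as in the Dynkin case. All other good indecomposables lie over multiples of $\delta$. Hence
\[h(H)=\Pi(\Delta^+_{\mathrm{re}})\cdot G',\]
where $G'$ is a power series in $z^\delta$.

\smallskip
\emph{Step 2: two inequalities.} By Lemmas \ref{tri} and \ref{relations} there are unique operators $D_i,D_i'$ on $H$ such that
\[[\bF_i,f]=\lambda_i\big(\bK_i\,D_i'(f)-\bK_i^{-1}D_i(f)\big),\]
with $\lambda_i$ as in \eqref{comm}. The $D_i$ satisfy the rule \eqref{der} with respect to left multiplication by the $\bE_j$. Let $Z\subset H$ be their common kernel. We claim that
\begin{equation}\label{ineq}
h(\B)\,h(Z)\leq h(H)\leq h(C)\,h(Z).
\end{equation}

For $x\in T$ and $g\in Z$ we have $D_i(x(\bE)\,g)=(\partial_ix)(\bE)\,g$. Lift a homogeneous basis of $\B$ to $T$. Given a linear relation among the products of these lifts with a basis of $Z$, apply all monomials in the $D_i$ whose length is the greatest length of a lift that occurs. By the definition of $\J$, the coefficients of the lifts of that length vanish. This proves the first inequality.

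For the second, let $f\in H$ and $\gamma=\alpha_{i_1}+\dots+\alpha_{i_l}$. Expand $\bF_{i_1}\cdots\bF_{i_l}f$ using Lemma \ref{tri}, and discard the terms whose factor in $\DHall^-$ has nonzero degree. The coefficient of $(\bK_{i_1}\cdots\bK_{i_l})^{-1}$ is $D_{i_1}\cdots D_{i_l}f$ times a nonzero constant. This constant depends only on $\gamma$, because the form is symmetric. So every homogeneous relation among the $\bF_i$ also holds among the $D_i$. The span $\mathcal D_\gamma$ of the monomials of degree $\gamma$ in the $D_i$ therefore has dimension at most $\dim C_\gamma$.

Choose a graded projection $\pi\colon H\to Z$, and consider the map
\[H_\beta\lra\bigoplus_\gamma\Hom(\mathcal D_\gamma,Z_{\beta-\gamma}),\qquad f\mapsto\big(D\mapsto\pi(Df)\big).\]
It is injective, since for $f\neq0$ a longest monomial $D$ with $Df\neq0$ has $Df\in Z$. This proves \eqref{ineq}.

\smallskip
\emph{Step 3: a minimal relation.} Suppose that $h(C)\neq h(\B)$, and let $\beta$ be a minimal degree in which they differ. Then $\J$ maps to zero in $C$ in all degrees below $\beta$, while the image of $\J_\beta$ is nonzero. Since $\J$ is stable under the $\partial_i$, this image lies in $Z$. So $Z_\beta\neq0$.

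By \eqref{ineq}, Step 1 and Theorem \ref{pbw}(ii), the series
\[h(H)-h(\B)\,h(Z)=\Pi(\Delta^+_{\mathrm{re}})\cdot\big(G'-G\,h(Z)\big)\]
vanishes in degrees below $\beta$, and is non-negative in degree $\beta$. The same is then true of $G'-G\,h(Z)$. So the coefficient of $z^\beta$ in $G'$ is at least $\dim Z_\beta>0$, and it follows that $\beta=l\delta$ for some $l>0$.

Let $\J'$ be the ideal of $T$ generated by the components of $\J$ of degree below $\beta$. It is a Hopf ideal, and the elements of $\J_\beta$ are primitive in $T/\J'$. The square of the antipode fixes primitive elements. On the other hand, it acts on any monomial $e_{i_1}e_{i_2}\cdots$ of degree $\beta$ by the scalar
\[\prod_{b<c}\theta_{i_bi_c}\theta_{i_ci_b}=t^{(\beta,\beta)-\sum_b(\alpha_{i_b},\alpha_{i_b})}=t^{-2l(m-n)},\]
which is not $1$. Hence $\J_\beta\subset\J'$, and so $\J_\beta$ maps to zero in $C$. This contradiction shows that $h(C)=h(\B)$, and Corollary \ref{criterion} gives the embedding.
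\end{proof}

\end{document}
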